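\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Tangent functions for the Lane--Emden equation]{Uniqueness of tangent functions for the supercritical Lane--Emden equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nonnegative stationary solution of $-\Delta u=u^p$ has a unique tangent function at every point, for all supercritical exponents in dimensions $n\le 4$, and for supercritical $p<n/(n-4)$ in higher dimensions. No pointwise bound is assumed. The singularity need not be isolated, and the tangent function may itself be singular along rays.
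\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$ and $p>\frac{n+2}{n-2}$. A function $0\le u\in H^1_{\rm loc}\cap L^{p+1}_{\rm loc}(\Omega)$, $\Omega\subset\R^n$, is a \emph{stationary solution} of the Lane--Emden equation
\begin{equation}\label{E:LE}
-\Delta u=u^p
\end{equation}
if it solves \eqref{E:LE} weakly and is also critical for $\int\frac12|\nabla u|^2-\frac1{p+1}u^{p+1}$ under compactly supported deformations of the domain. Put
\[
m=\frac2{p-1},\qquad a=n-2-2m>0 .
\]
Pacard \cite{Pac93,Pac94} showed that such solutions obey a monotonicity formula and are smooth outside a closed $\mathcal H^a$-null set. To study a singular point $x_0$ one considers the rescalings $u_\rho(x)=\rho^mu(x_0+\rho x)$. By monotonicity, every sequence $\rho_i\downarrow0$ has a subsequence along which they converge weakly to a homogeneous solution $|x|^{-m}w(x/|x|)$, called a \emph{tangent function}. The basic question is whether the limit depends on the sequence.

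The answer is classical at an isolated singularity satisfying $u\le C|x-x_0|^{-m}$. In that case $w$ is smooth, and Bidaut-V\'eron--V\'eron \cite{BVV91} proved uniqueness using the \L ojasiewicz inequality of Simon \cite{Sim83}; see Xu--Yang \cite{XY26} for recent work along these lines. For $p<\frac{n+1}{n-3}$, that is $a<1$, the pointwise bound is automatic and $w$ is constant. Once $a\ge1$ this is no longer the situation. Energy can concentrate on rays when $a=1$, and $w$ can be singular when $a>1$. The blow-up analysis of Wang--Wei \cite{WW15} and the stratification of Fu--Wang--Zhang \cite{FWZ24} give rectifiability of the singular set for all $p$. They do not address uniqueness at a given point, and we know of no uniqueness theorem allowing an arbitrary singular $w$.

We settle the question at every point whenever $a<2$.

\begin{theorem}\label{thm:main}
Let $n\geq 3$ and $p>\frac{n+2}{n-2}$, and if $n\ge5$ assume $p<\frac n{n-4}$. Let $u\ge0$ be a stationary solution of \eqref{E:LE} in $\Omega$, and let $x_0\in\Omega$. Then $u$ has a unique tangent function $|x|^{-m}w(x/|x|)$ at $x_0$, and there are $C,\gamma>0$ such that
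\[
\|\rho^mu(x_0+\rho\,\cdot)-w\|_{L^2(\Sp^{n-1})}\le C|\log\rho|^{-\gamma}\qquad\text{for all small }\rho .
\]
The measures $|\nabla u_\rho|^2dx$ and $u_\rho^{p+1}dx$ also converge as $\rho\to0$. If $a\ne1$, then $u_\rho$ converges strongly in $H^1_{\rm loc}\cap L^{p+1}_{\rm loc}(\R^n)$.
\end{theorem}

\begin{remark*}
The new range is $\frac{n+1}{n-3}\le p<\frac n{n-4}$, which in $\R^4$ consists of all $p\ge5$. For $1<a<2$ we will see that $w$ has finitely many singular points. Thus the singular set of $u$ can approach $x_0$ only along finitely many fixed directions. We do not treat $p\ge\frac n{n-4}$ for $n\geq5$, nor tangent functions at infinity.
\end{remark*}

Write $d=n-1$ and $\Lambda=m(n-2-m)$. Call $w\ge0$ a \emph{profile} if $|x|^{-m}w(x/|x|)$ is a stationary solution in $\R^n\setminus\{0\}$. Profiles are critical points of
\[
E(w)=\int_{\Sp^d}e(w),\qquad e(w)=\tfrac12|\nabla w|^2+\tfrac\Lambda2w^2-\tfrac1{p+1}w^{p+1}.
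\]
For $a>1$ there are many of them: Dancer--Guo--Wei \cite{DGW12} found infinitely many smooth profiles by desingularizing a singular one. Our second result says that critical values can only accumulate from below.

\begin{theorem}\label{thm:order}
Let $1<a<2$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The set of energies $E(w)$ of profiles is well-ordered.
\item If smooth profiles $w_j$ of bounded energy converge in $L^2$ to a singular profile $w$, then $E(w_j)<E(w)$ for all large $j$.
\end{enumerate}
\end{theorem}

\begin{remark*}
By (ii), the usual two-sided \L ojasiewicz--Simon inequality is false near any singular profile which is a limit of smooth ones.
\end{remark*}

\textbf{Overview of the Proof.} In the variables $v(t,\theta)=e^{-mt}u(x_0+e^{-t}\theta)$, equation \eqref{E:LE} reads
\begin{equation}\label{E:cyl}
v_{tt}-av_t=\M(v):=-\Delta v+\Lambda v-v^p,
\end{equation}
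with $\Delta$ the Laplacian of $\Sp^d$. The monotone quantity is $\Theta(t)=E(v(t))-\frac12\|v_t(t)\|_{L^2}^2$. Since $\Theta$ decreases to its limit, uniqueness needs only an \emph{upper} bound for it in terms of $v_t$. This half of the \L ojasiewicz inequality survives, and it is our main estimate.

\begin{theorem}[One-sided \L ojasiewicz inequality]\label{thm:loj}
Let $0<a<2$, $A<\infty$ and $\Theta_0\in\R$. There are $\eps,\gamma\in(0,1)$, depending on $n,p,A,\Theta_0$, with the following property. Let $v$ be the function on $(-3,3)\times\Sp^d$ associated with a nonnegative stationary solution on an annulus. Suppose
\[
\iint|Dv|^2+v^{p+1}\le A,\qquad \delta:=\Big(\iint v_t^2\Big)^{1/2}\le\eps,\qquad\Theta(0)\le\Theta_0+\eps .
\]
Then $\Theta(0)-\Theta_0\le\delta^{1+\gamma}$.
\end{theorem}

We prove this on a single well-chosen slice $\{t\}\times\Sp^d$. The slice is selected by a maximal function, as in Lin--Rivi\`ere \cite{LR02}. As in Edelen--Minter \cite{EM24}, the model to which it is compared may change from one slice to the next, and only the resulting inequality for $\Theta$ is iterated.

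Suppose $1<a<2$ and $v$ is close to a singular profile. The difficulty is that the slice may smooth out the singular points at some tiny scale $\lambda$. The tails of the resulting bubbles oscillate in $\log\lambda$, so the nearby configurations do not form an analytic family. We therefore compare the slice with an analytic family of functions that remain singular. The comparison has errors of two kinds. The bubbles contribute a strictly negative multiple of $\lambda^{a-1}$ (Lemma \ref{lem:sign}). Their tails contribute a quadratic term, which a priori is at least as large and has no sign. This term combines with the energy of the family into a quantity of higher order (Lemma \ref{lem:finite}), so the negative term wins. When $a=1$ the slice is close to a sum of Yamabe bubbles, and the required sign comes from their interaction.

\L ojasiewicz inequalities near singular or bubbling objects were obtained for other problems by Sz\'ekelyhidi \cite{Sze20}, Malchiodi--Rupflin--Sharp \cite{MRS24} and Li \cite{Li26}. Our finite-dimensional reduction is Simon's, in a form with compactly supported multipliers that is also used in \cite{OAI26}.

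\subsection{Organization}
Section \ref{sec:prelim} collects the results we quote, computes the sign of a bubble, and proves the finite-dimensional inequality. Section \ref{sec:estimates} contains the comparison near a singular profile. Theorem \ref{thm:loj} is proved in Section \ref{sec:loj}, and Theorems \ref{thm:main} and \ref{thm:order} in Section \ref{sec:proofs}.

\section{Preliminaries and Notation}\label{sec:prelim}

All solutions are nonnegative, and hence either positive or identically zero, being superharmonic. On $\R\times\Sp^d$ we write $\nabla$ for the spherical gradient and $D$ for the full gradient. Constants $C$ may change between lines.

Up to a null Lagrangian, the functional for $u$ equals $\iint e^{-at}(\frac12v_t^2+e(v))$. Deforming $v$ by a diffeomorphism amounts to deforming $u$ and multiplying it by a smooth factor. So $v$ is critical under deformations of the cylinder. Put $H=e(v)-\frac12v_t^2$. Let $\vartheta(t)$ be a test function, $\chi$ a $C^1$ function on $\Sp^d$, and $Y$ a vector field on $\Sp^d$. The deformations $e^{at}\vartheta\chi\,\partial_t$ and $e^{at}\vartheta Y$ give
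\begin{gather}
\frac d{dt}\int\chi H=-a\int\chi v_t^2-\int v_t\nabla\chi\cdot\nabla v,\label{E:H1}\\
\iint\vartheta\big[(e(v)+\tfrac12v_t^2)\dv Y-\nabla Y(\nabla v,\nabla v)\big]=\iint(\vartheta'+a\vartheta)\,v_t\,Y\cdot\nabla v.\label{E:H2}
\end{gather}
By $\int\chi H(t)$ we always mean the absolutely continuous representative given by \eqref{E:H1}. In particular $\Theta=\int H$ satisfies $\Theta'=-a\int v_t^2$. Testing \eqref{E:cyl} with $\xi v$ gives
\begin{equation}\label{E:H3}
\iint\xi\,(|Dv|^2+\Lambda v^2-v^{p+1})=\tfrac12\iint(\xi_{tt}+a\xi_t+\Delta\xi)\,v^2 .
\end{equation}
Hence a profile satisfies
\begin{equation}\label{E:profile}
E(w)=\big(\tfrac12-\tfrac1{p+1}\big)\int w^{p+1}=\big(\tfrac12-\tfrac1{p+1}\big)\int|\nabla w|^2+\Lambda w^2 .
\end{equation}

Let $\Theta_u(x,\rho)$ be the value of $\Theta(-\log\rho)$ for the cylinder variables centered at $x$. It is nondecreasing in $\rho$, and constant exactly when $u$ is homogeneous about $x$. It differs from a weighted average of $\int H$ by a weighted integral of $v_t^2$. It is therefore continuous in $(x,\rho)$ and under strong convergence of $u$.

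\begin{theorem}[\cite{Pac93,Pac94,WW15}; see also {\cite[Section 2]{FWZ24}}]\label{thm:reg}
Write $\mathcal E(x,\rho)=\rho^{-a}\int_{B_\rho(x)}|\nabla u|^2+u^{p+1}$ for a stationary solution $u$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\mathcal E(0,2)\le A$, then $\mathcal E(x,\rho)\le C(n,p,A)$ for $x\in B_1$ and $\rho\le\frac12$.
\item There is $\eps_0>0$ such that $\mathcal E(x,\rho)\le\eps_0$ implies $u\le C\rho^{-m}$ on $B_{\rho/2}(x)$. In particular the singular set is $\mathcal H^a$-null.
\item If $a$ is not an integer, every sequence of stationary solutions with locally bounded energy has a subsequence converging strongly in $H^1_{\rm loc}\cap L^{p+1}_{\rm loc}$ to a stationary solution.
\end{enumerate}
\end{theorem}

By (ii), the convergence in (iii) is smooth away from the singular set of a positive limit. It also follows, for nonintegral $a$, that the singular points are those with $\Theta_u(x,0+)>0$.

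\subsection{Solutions invariant along a line}
In this subsection $1<a<2$. Equivalently, $d\ge3$ and $\frac{d+2}{d-2}<p<\frac{d+1}{d-3}$, the last bound being void if $d=3$. Set
\[
b=\frac{a-1}2=\frac{d-2}2-m\in(0,\tfrac12),\qquad L^{p-1}=m(d-2-m),\qquad U(x)=L|x|^{-m}\ \text{ on }\R^d .
\]
We use two classification theorems.
\begin{itemize}
\item (Gidas--Spruck \cite{GS81}; \cite[Theorem 6.1]{BVV91}.) If $k\ge2$, $(k-2)p<k+2$ and $0<(p-1)c\le k$, then smooth positive solutions of $-\Delta w+cw=w^p$ on $\Sp^k$ are constant. This applies with $k=d-1$ and $c=L^{p-1}$.
\item (Zou \cite{Zou95}.) For $p$ in the present range, a smooth positive solution of \eqref{E:LE} on $\R^d$ that is $O(|x|^{-m})$ at infinity is radial about some point.
\end{itemize}
Let $Q$ be the radial solution on $\R^d$ with $Q(0)=1$. Put $Q_\mu(x)=\mu^{-m}Q(x/\mu)$ for $\mu>0$, and $Q_0=U$. We also regard these as functions on $\R^n=\R\times\R^d$, and we put $\Theta_*=\Theta_U(0,1)>0$.

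\begin{lemma}\label{lem:class}
Let $u\not\equiv0$ be a stationary solution on $\R\times\R^d$ which is independent of the first variable and has $\sup_\rho\mathcal E(0,\rho)<\infty$. Then $u$ is a translate of $Q_\mu$ for some $\mu\ge0$.
\end{lemma}

\begin{proof}
Suppose first that $u$ is homogeneous. A singular point off the axis would produce a half-plane of singular points, which is impossible as $a<2$. So $u$ is smooth on $\Sp^{d-1}$, and the first classification theorem gives $u=U$.

In general, the blow-downs of $u$ are homogeneous. They are nonzero, since otherwise $\Theta_u(0,\cdot)\equiv0$ and then $u\equiv0$ by \eqref{E:profile}. So they all equal $U$. Thus $|x|^mu\to L$ at infinity in $\R^d$, and $\Theta_u(x,\infty)=\Theta_*$ for every $x$. If $x$ is a singular point, the tangent functions at $x$ also equal $U$. Then $\Theta_u(x,\cdot)$ is constant, and $u$ is a translate of $U$. If there is no singular point, Zou's theorem applies.
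\end{proof}

Let
\[
T(x,y)=\tfrac12(x^p+y^p)(x-y)-\tfrac1{p+1}(x^{p+1}-y^{p+1})
\]
be the error in the trapezoid rule. When $x$ and $y$ are comparable, $|T(x,y)|\le Cy^{p-2}|x-y|^3$. For positive $C^2$ functions $v$ and $V$, with $\varphi=v-V$, we have the pointwise identity
\begin{equation}\label{E:trap}
e(v)-e(V)=\tfrac12\dv\big(\varphi\nabla(v+V)\big)+\tfrac12\big(\M(v)+\M(V)\big)\varphi+T(v,V).
\end{equation}
This holds for any metric and any value of $\Lambda$.

\begin{lemma}\label{lem:sign}
There is $c_0>0$ such that $\int_{\R^d}T(Q_\mu,U)=-c_0\mu^{2b}$ for all $\mu\ge0$.
\end{lemma}

\begin{proof}
By scaling we may take $\mu=1$. The function $y(s)=e^{ms}Q(e^s)$ solves
\[
y''+2by'+W'(y)=0,\qquad W(y)=\tfrac1{p+1}y^{p+1}-\tfrac12L^{p-1}y^2 .
\]
It starts from $(y,y')=(0,0)$ at $s=-\infty$, stays positive, and dissipates energy. Hence $(y,y')\to(L,0)$ as $s\to+\infty$. Put
\[
G=\tfrac12y'^2+b(y-L)y'+W(y)-W(L).
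\]
The trapezoid rule is exact for quadratics, so $T(y,L)=\frac12W'(y)(y-L)-W(y)+W(L)$. Differentiating $G$ gives
\[
G'+2bG=-2b\,T(y,L).
\]
Since $W''(L)=d-2+2b>b^2$, for large $s$ the function $G$ is comparable to $(y-L)^2+y'^2$. This never vanishes, by uniqueness for the ODE. Therefore $G'/G=-2b+O(G^{1/2})$. So $G$ decays exponentially, and $e^{2bs}G$ has a finite positive limit as $s\to+\infty$. It tends to zero as $s\to-\infty$. We conclude that
\[
\int_{\R^d}T(Q,U)=|\Sp^{d-1}|\int_\R e^{2bs}T(y,L)\,ds=-\frac{|\Sp^{d-1}|}{2b}\lim_{s\to+\infty}e^{2bs}G<0.\qedhere
\]
\end{proof}

\subsection{A finite-dimensional inequality}
The factor $\frac12$ in the next lemma is essential. It is the same factor that appears in \eqref{E:trap}.

\begin{lemma}\label{lem:finite}
Let $F:\R^l\to\R$ and $\sigma:\R^l\to\R^k$ be real analytic near $0$, with $\sigma(0)=0$. There are $C<\infty$ and $\gamma\in(0,1)$ such that, for $(z,h)\in\R^l\times\R^k$ near $0$,
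\[
\big|F(z)-F(0)+\tfrac12\sigma(z)\cdot h\big|\le C\big(|\nabla F(z)+D\sigma(z)^Th|+|\sigma(z)|^2+|h|^2\big)^{1+\gamma}.
\]
\end{lemma}

\begin{proof}
Write the claim as $|G|\le CK^{1+\gamma}$. Where $K=0$ we have $h=0$ and $\nabla F=0$. So $G=0$ on $\{K=0\}$ in a small closed ball $B$ about the origin, by the classical gradient inequality for $F$.

Let $s\mapsto(z(s),h(s))$ be an analytic arc in $B$, with $K=0$ at $s=0$ and $K>0$ for $s>0$. Along it,
\[
G'=(\nabla F+D\sigma^Th)\cdot z'+\tfrac12(\sigma\cdot h'-h\cdot\sigma').
\]
If $(\sigma,h)$ vanishes identically on the arc, so does the last term. Otherwise $(\sigma,h)=s^\nu(\sigma_0,h_0)+O(s^{\nu+1})$ with $\nu\ge1$ and $(\sigma_0,h_0)\ne0$. The terms of order $s^{2\nu-1}$ in $\sigma\cdot h'-h\cdot\sigma'$ cancel, so this expression is $O(s^{2\nu})=O(|\sigma|^2+|h|^2)$. In either case $|G'|\le CK$. As $K$ is comparable to a power of $s$, we get $|G|\le CsK$, and $G/K\to0$ along the arc.

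By the curve selection lemma, $G/K$ extended by zero to $\{K=0\}$ is continuous on $B$. It is subanalytic and vanishes wherever $K$ does. \L ojasiewicz's inequality for subanalytic functions \cite[Theorem 6.4]{BM88} gives $|G/K|\le CK^\gamma$.
\end{proof}

\section{Estimates}\label{sec:estimates}

Throughout this section $1<a<2$, and $w$ is a profile with at least one singular point. At a point of a singular ray, every tangent function of $|x|^{-m}w$ is nonzero, homogeneous, and invariant along the ray. By Lemma \ref{lem:class} it equals $U$. Hence the singular points of $w$ are isolated; call them $P_1,\dots,P_N$. With $r=\dist(\cdot,\{P_i\})$, we have $r^mw\to L$ as $r\to0$, and the corresponding scale-invariant convergence holds for all derivatives. Fix $s>0$ so that the balls $B_{4s}(P_i)\subset\Sp^d$ are disjoint.

\subsection{An analytic family of singular functions}
Let $X_\beta$ be the weighted $C^{2,1/2}$ space on $\Sp^d\setminus\{P_i\}$ of functions of size $O(r^{\beta-m})$. Let $Y_\beta$ be the weighted $C^{0,1/2}$ space of functions of size $O(r^{\beta-m-2})$. In both cases derivatives and H\"older seminorms are measured at scale $r$.

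The model operator $\LL_0=-\Delta-pU^{p-1}$ on $\R^d\setminus\{0\}$ annihilates $|x|^{\beta-m}$ times a spherical harmonic of degree $k$ exactly when
\[
\beta^2+2b\beta+d-2+2b=k(k+d-2).
\]
For $k=0$ the roots are nonreal, with real part $-b$. For $k=1$ they are $-1$ and $1-2b$. For $k\ge2$ they lie outside $[-1,1-2b]$. So no root has real part in
\[
I=(-b,\,1-2b)\ni0 .
\]
By the standard theory on a cone \cite{MP78,LM85}, for $\beta\in I$ the operator $\LL_0$ is an isomorphism between the corresponding weighted spaces on $\R^d\setminus\{0\}$. Its inverses for different $\beta\in I$ agree on the intersection of their domains.

\begin{lemma}\label{lem:linear}
Let $\LL=-\Delta+\Lambda-c$, where $c$ is smooth away from the $P_i$ and $r^2c\to pL^{p-1}$ as $r\to0$, in scale-invariant H\"older norms. Let $\beta,\beta'\in I$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\varphi\in X_\beta$ and $\LL\varphi\in Y_{\beta'}$, then $\varphi\in X_{\beta'}$.
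\item $\LL:X_\beta\to Y_\beta$ is Fredholm, and $Y_\beta=\LL X_\beta+C_c^\infty(\Sp^d\setminus\{P_i\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In normal coordinates on a small ball about $P_i$, the operator $\LL$ is the restriction of an operator on $\R^d\setminus\{0\}$ which is a small perturbation of $\LL_0$, for both weights. A Neumann series inverts it, compatibly for the two weights. Applying this inverse to a cut-off of $\varphi$ gives (i). Patching these inverses with an interior parametrix gives (ii).
\end{proof}

Fix $\beta_0\in I$ with $\beta_0>0$. Let $w_0$ be a positive function, smooth away from the $P_i$ and equal to $Lr^{-m}$ near them. Then $\M(w_0)\in Y_2$ and $w-w_0\in X_0$. Part (i), with $c=p\int_0^1(w_0+x(w-w_0))^{p-1}dx$, shows that $w-w_0\in X_{\beta_0}$.

From now on $\LL=-\Delta+\Lambda-pw^{p-1}$. Choose $\psi=(\psi_1,\dots,\psi_k)$ in $C_c^\infty(\Sp^d\setminus\{P_i\})$ forming a basis of a complement to $\LL X_{\beta_0}$. Choose a linear map $\ell$, given by integration against finitely many functions in the same class, which restricts to an isomorphism from $\ker\LL$ onto some $\R^{k'}$. By Lemma \ref{lem:linear},
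\begin{equation}\label{E:iso}
(\varphi,\sigma)\longmapsto\big(\LL\varphi-\sigma\cdot\psi,\ \ell(\varphi)\big),\qquad X_\beta\times\R^k\to Y_\beta\times\R^{k'},
\end{equation}
is an isomorphism for \emph{every} $\beta\in I$.

We also let the singular points move. For $q=(q_1,\dots,q_N)$ near $(P_1,\dots,P_N)$, let $e^{A_i}$ be the small rotation in the plane of $P_i$ and $q_i$ that takes $P_i$ to $q_i$. Let $\chi_i$ be a cut-off equal to $1$ on $B_{2s}(P_i)$ and supported in $B_{3s}(P_i)$. Put $\Phi_q(\theta)=\exp(\sum_i\chi_i(\theta)A_i)\theta$. These diffeomorphisms depend analytically on $q$. The pull-back metric $g_q=\Phi_q^*g_{\Sp^d}$ is the round one outside the annuli $\{2s\le r\le3s\}$. Let $E_q$ be the energy for $g_q$. Let $\M_q$ be its gradient with respect to the fixed round $L^2$ product, that is, the operator $\M$ of $g_q$ times the volume density of $g_q$.

The map $(q,\varphi)\mapsto\M_q(w+\varphi)$ is analytic from a neighbourhood of $(P,0)$ in $(\Sp^d)^N\times X_{\beta_0}$ to $Y_{\beta_0}$, because $w$ is comparable to $r^{-m}$. By \eqref{E:iso} and the implicit function theorem, there are $V_z\in w+X_{\beta_0}$ and $\sigma(z)\in\R^k$, analytic in $z=(q,y)$, such that
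\begin{equation}\label{E:family}
\M_q(V_z)=\sigma(z)\cdot\psi,\qquad\ell(V_z-w)=y .
\end{equation}
We use coordinates in which $(P,0)$ is $z=0$, so that $V_0=w$ and $\sigma(0)=0$. The energy density of $V_z$ is $O(r^{2b-d})$, which is integrable. Thus
\[
F(z)=E_q(V_z)
\]
is analytic, with $F(0)=E(w)$. Let $\gamma=\gamma(w)$ be the exponent given by Lemma \ref{lem:finite} for $F$ and $\sigma$.

\subsection{The slice and the scale}
Let $v_j$ be solutions as in Theorem \ref{thm:loj}, with energy at most $A$, converging locally strongly to $w$. Let $u_j$ be the corresponding solutions on an annulus about $\Sp^d\subset\R^n$. Suppose that $\iint(\partial_tv_j)^2\le\delta_j^2$, where $0<\delta_j\to0$. We freely pass to subsequences and often drop the index $j$.

By the weak type inequality for the maximal function, after translating $t$ by at most $1$ we may assume
\begin{equation}\label{E:max}
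\int_{-\rho}^\rho\int_{\Sp^d}v_t^2\le C\delta^2\rho\qquad\text{for all }0<\rho\le1 .
\end{equation}
The translation changes $\Theta(0)$ by at most $a\delta^2$.

\begin{lemma}\label{lem:scale}
Along a subsequence there are scales $\lambda_j\to0$ with $\delta_j\le\lambda_j^{3b/2}$, points $q_{j,i}\to P_i$ in $\Sp^d$, and numbers $\mu_i\ge0$, such that the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The rescalings of $u_j$ about $q_{j,i}$ at scale $\lambda_j$ converge to $Q_{\mu_i}$, with axis $\R P_i$.
\item If $\rho_j\to0$ and $\rho_j/\lambda_j\to\infty$, the rescalings about $q_{j,i}$ at scale $\rho_j$ converge to $U$.
\item Either $\delta_j=\lambda_j^{3b/2}$ for all $j$, or some $\mu_i$ is positive.
\end{enumerate}
The convergence is locally strong, and smooth away from the axis.
\end{lemma}

\begin{proof}
Let $\lambda_j$ be the least $\rho\ge\delta_j^{2/(3b)}$ such that
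\begin{equation}\label{E:lambda}
\max\big\{\Theta_{u_j}(q,\rho):q\in\overline B_s(P_i)\big\}\ge\tfrac12\Theta_*\qquad\text{for every }i,
\end{equation}
and let $q_{j,i}$ attain these maxima. The limit solution has density $\Theta_*$ at $P_i$ and density zero at the other points of $\overline B_s(P_i)$. By continuity and monotonicity of $\Theta$, it follows that $\lambda_j\to0$ and $q_{j,i}\to P_i$.

Rescale about $q_{j,i}$ at any scales $\rho_j\to0$ with $\rho_j\ge\lambda_j$. By \eqref{E:max}, the rescaled integral of $v_t^2$ over a fixed ball is $O(\delta_j^2\rho_j^{-2b})$, which tends to zero. So any limit is invariant in the direction $P_i$. It is nonzero by \eqref{E:lambda}, and it satisfies the hypotheses of Lemma \ref{lem:class} by Theorem \ref{thm:reg}.

If $\rho_j/\lambda_j\to\infty$, the limit has density at least $\frac12\Theta_*$ at the origin, so it is $U$. This is (ii). If $\rho_j=\lambda_j$, the limit is a translate of some $Q_{\mu_i}$. Moving $q_{j,i}$ by $O(\lambda_j)$ centers it and does not affect (ii).

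Finally, suppose $\lambda_j>\delta_j^{2/(3b)}$ along a subsequence. Then equality holds in \eqref{E:lambda} at $\rho=\lambda_j$ for some $i$, which we may take independent of $j$. The corresponding limit has $\Theta(x,1)\le\frac12\Theta_*$ for all $x\in\R^d$. It is therefore not a translate of $U$, and $\mu_i>0$.
\end{proof}

\subsection{The comparison}

\begin{prop}\label{prop:main}
In the setting of Lemma \ref{lem:scale},
\[
\Theta_j(0)-E(w)\le C\delta_j^{1+\gamma}+\lambda_j^{2b}\Big(-c_0\sum_i\mu_i^{2b}+o(1)\Big).
\]
\end{prop}

\begin{proof}
Fix $\tau\in(0,b/3)$ so small that $(b-\tau)(1+\gamma)>b$. Put $\eta=\lambda^{b-\tau}$. Since $\delta\le\lambda^{3b/2}$,
\begin{equation}\label{E:small}
\delta\eta+\eta^3+\eta^{2+2\gamma}=o(\lambda^{2b}).
\end{equation}
With $q=(q_{j,i})_i$, define
\[
\hat v=v(0,\Phi_q(\cdot)),\qquad z=(q,\ell(\hat v-w)),\qquad V=V_z,\qquad\varphi=\hat v-V .
\]
Then $z\to0$ and $\ell(\varphi)=0$. Write $\sigma=\sigma(z)$ and $h=\int\psi\varphi\in\R^k$. Let $\zeta_0$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\zeta_R=\zeta_0(r/R\lambda)$ and $\zeta=\zeta_1$.

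By Lemma \ref{lem:scale} and smooth convergence to $w$ away from the $P_i$, the function $\hat v$ is smooth and comparable to $r^{-m}$ on $\{r\ge\lambda\}$, with scale-invariant bounds on its derivatives. The same holds for $v$ on the corresponding balls of radius $r/4$ in the cylinder. On those balls $v_t$ solves the linearization of \eqref{E:cyl}. Interior estimates and \eqref{E:max} give $r^k|D^kv_t|\le C_k\delta r^{-d/2}$ at $t=0$. As $d/2+1=m+2+b$, the function $f=\M_q(\hat v)$ satisfies
\begin{equation}\label{E:f}
|f|+r|\nabla f|\le C\delta\,r^{-m-2-b}\qquad\text{on }\{r\ge\lambda\}.
\end{equation}

\smallskip\noindent\emph{Step 1: distance to the family.} We claim that
\begin{equation}\label{E:phi}
|\varphi|+r|\nabla\varphi|\le C\eta\,r^{-m-b+\tau}\ \text{ on }\{r\ge\lambda\},\qquad|\sigma|+|h|\le C\eta .
\end{equation}
By Lemma \ref{lem:scale}(ii), $\|\zeta_{R/2}\varphi\|_{X_0}$ is as small as we please if $R$ is large and then $j$ is large. Let $\widetilde\LL$ be the average over $x\in[0,1]$ of the linearization of $\M_q$ at $V+x\zeta_{R/2}\varphi$. Take $\beta=-b+\tau\in I$. We can fix $R$ so that, for large $j$, the map \eqref{E:iso} remains invertible with $\widetilde\LL$ in place of $\LL$, with uniformly bounded inverse. By \eqref{E:family},
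\[
\widetilde\LL(\zeta_R\varphi)+\sigma\cdot\psi=\zeta_Rf+[\widetilde\LL,\zeta_R]\varphi,\qquad\ell(\zeta_R\varphi)=0 .
\]
By \eqref{E:f}, $\|\zeta_Rf\|_{Y_\beta}\le C\delta\lambda^{-\tau}\le C\eta$. The commutator is supported where $r$ is comparable to $\lambda$, and it has size $O(r^{-m-2})$. So its $Y_\beta$ norm is also at most $C\eta$. Hence $\|\zeta_R\varphi\|_{X_\beta}+|\sigma|\le C\eta$. On $\{\lambda\le r\le2R\lambda\}$ the first bound in \eqref{E:phi} only says $|\varphi|+r|\nabla\varphi|\le Cr^{-m}$, which we know. This proves \eqref{E:phi}.

\smallskip\noindent\emph{Step 2: the gradient.} We claim that
\begin{equation}\label{E:grad}
|\nabla F(z)+D\sigma(z)^Th|\le C(\delta+\eta^2).
\end{equation}
Let a dot denote the derivative in a unit direction of the parameter $z$. By $\dot E$ and $\dot\M$ we mean the derivatives of $E_q$ and $\M_q$ with the function held fixed. They only involve the annuli $\{2s\le r\le3s\}$, and $\dot\M$ is the gradient of $\dot E$. Let $\LL_V$ be the linearization of $\M_q$ at $V$. We have $\|\dot V\|_{X_{\beta_0}}\le C$ and
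\begin{equation}\label{E:dots}
\dot F=\dot E(V)+\int\M_q(V)\dot V,\qquad\LL_V\dot V=\dot\sigma\cdot\psi-\dot\M(V).
\end{equation}
The integration by parts in the first formula has no boundary term at the $P_i$, because $b>0$.

First we use stationarity. The field $Y=\dot\Phi_q\circ\Phi_q^{-1}$ is Killing near each $q_{j,i}$, and
\[
\dot E(\hat v)=\int_{\{t=0\}}e(v)\dv Y-\nabla Y(\nabla v,\nabla v).
\]
The integrand is supported in a fixed compact subset of the regular set of $w$. There $|v_t|+|Dv_t|\le C\delta$ for $|t|\le1$. So the integral differs by $O(\delta)$ from its average in $t$ against a fixed test function. That average is $O(\delta)$ by \eqref{E:H2} and Cauchy--Schwarz. Expanding $\dot E$ about $V$, we obtain
\begin{equation}\label{E:inner}
\dot E(V)+\int\dot\M(V)\varphi=O(\delta+\eta^2).
\end{equation}

Next we test the equation with $\zeta\dot V$. On $\{r\ge\lambda\}$ we have $f=\M_q(V)+\LL_V\varphi+O(V^{p-2}\varphi^2)$. By \eqref{E:f} and \eqref{E:phi},
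\[
\int\zeta|f\dot V|\le C\delta\int_0^\pi r^{b+\beta_0-1}dr,\qquad
\int\zeta V^{p-2}\varphi^2|\dot V|\le C\eta^2\int_0^\pi r^{2\tau+\beta_0-1}dr .
\]
Moving $\LL_V$ from $\varphi$ onto $\dot V$ produces terms supported in $\{\lambda\le r\le2\lambda\}$, of total size $O(\lambda^{2b+\beta_0})=O(\eta^2)$. For large $j$ we have $\zeta=1$ on the supports of $\psi$ and $\dot\M(V)$. Thus, by \eqref{E:dots},
\[
\int\M_q(V)\dot V+\dot\sigma\cdot h-\int\dot\M(V)\varphi=O(\delta+\eta^2).
\]
Adding \eqref{E:inner} gives $\dot F+\dot\sigma\cdot h=O(\delta+\eta^2)$, which is \eqref{E:grad}.

Lemma \ref{lem:finite}, together with \eqref{E:small}, \eqref{E:phi} and \eqref{E:grad}, now yields
\begin{equation}\label{E:Fbound}
F(z)+\tfrac12\sigma\cdot h-E(w)\le C\delta^{1+\gamma}+o(\lambda^{2b}).
\end{equation}

\smallskip\noindent\emph{Step 3: the energy.} The slice need not be regular in $\{r<\lambda\}$, so there we use \eqref{E:H1}. Let $\chi=(1-\zeta)\circ\Phi_q^{-1}$. By \eqref{E:H1}, \eqref{E:max} and Theorem \ref{thm:reg}(i), for $|t|\le\lambda$,
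\[
\Big|\int\chi H(t)-\int\chi H(0)\Big|\le C\delta^2\lambda+C(\delta^2\lambda)^{1/2}(\lambda^{a-2})^{1/2}\le C\delta\lambda^b=o(\lambda^{2b}).
\]
Average over $|t|\le\lambda$ and use the strong convergence in Lemma \ref{lem:scale}(i). Write $e_0(\phi)=\frac12|\nabla\phi|^2-\frac1{p+1}\phi^{p+1}$ on $\R^d$, and regard $\zeta_0$ as a radial function there. We get
\begin{equation}\label{E:core}
\lambda^{-2b}\Big(\int\chi H(0)-\int(1-\zeta)e(V)\Big)\to\sum_i\int_{\R^d}(1-\zeta_0)\big(e_0(Q_{\mu_i})-e_0(U)\big).
\end{equation}

Near the support of $1-\chi$ the solution is smooth at $t=0$, and $H\le e(v)$. Multiply \eqref{E:trap}, for the metric $g_q$, by $\zeta$ and integrate:
\[
\int\zeta\big(e(\hat v)-e(V)\big)\,d{\rm vol}_{g_q}=\tfrac12\sigma\cdot h+\tfrac12\int\zeta f\varphi+\int\zeta\,T(\hat v,V)\,d{\rm vol}_{g_q}-\tfrac12\int\varphi\nabla\zeta\cdot\nabla(\hat v+V).
\]
By \eqref{E:f} and \eqref{E:phi}, $|\int\zeta f\varphi|\le C\delta\eta\int_0^\pi r^{\tau-1}dr=o(\lambda^{2b})$. Also
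\[
|T(\hat v,V)|\le Cr^{2b-d}(\lambda/r)^{3(b-\tau)}\qquad\text{on }\{r\ge\lambda\},
\]
and $3(b-\tau)>2b$. The region $\{r\ge s\}$ contributes $O(\eta^3)$. Near each $P_i$ we rescale by $\lambda$ and apply dominated convergence. The last two integrals in the identity, with their coefficients and divided by $\lambda^{2b}$, therefore converge to
\begin{equation}\label{E:tail}
\sum_i\int_{\R^d}\zeta_0\,T(Q_{\mu_i},U)-\tfrac12(Q_{\mu_i}-U)\nabla\zeta_0\cdot\nabla(Q_{\mu_i}+U).
\end{equation}
Now apply \eqref{E:trap} on $\R^d$, with $\Lambda=0$, to the two solutions $Q_{\mu_i}$ and $U$, and integrate against $1-\zeta_0$. The boundary term on a sphere of radius $\rho$ about the origin is $O(\rho^{2b})$. We find that \eqref{E:tail} and the limit in \eqref{E:core} add up to $\sum_i\int_{\R^d}T(Q_{\mu_i},U)$. By Lemma \ref{lem:sign},
\[
\Theta(0)\le F(z)+\tfrac12\sigma\cdot h+\lambda^{2b}\Big(-c_0\sum_i\mu_i^{2b}+o(1)\Big).
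\]
Combining this with \eqref{E:Fbound} completes the proof. The error $a\delta^2$ from translating $t$ is absorbed in $C\delta^{1+\gamma}$.
\end{proof}

\section{Proof of Theorem \ref{thm:loj}}\label{sec:loj}

If the theorem fails, there are solutions $v_j$ of energy at most $A$, and numbers $\delta_j\to0$, with
\[
\iint(\partial_tv_j)^2\le\delta_j^2,\qquad\Theta_0+\delta_j^{1+1/j}<\Theta_j(0)\le\Theta_0+1/j .
\]
Increasing $\delta_j$ slightly, we may assume $\delta_j>0$. For a contradiction it suffices to find $C$ and $\gamma'>0$ such that, along a subsequence,
\begin{equation}\label{E:goal}
\Theta_j(0)-\Theta_0\le C\delta_j^{1+\gamma'}.
\end{equation}

\subsection{The case $a\ne1$}
By Theorem \ref{thm:reg}, a subsequence converges locally strongly to a profile $w$, and $E(w)=\Theta_0$.

Suppose $w$ has no singular point, as is always the case when $a<1$. Then $v_j\to w$ locally in $C^2$, and interior estimates for $\partial_tv_j$ give $\|\M(v_j(0))\|_{L^2}\le C\delta_j$. If $w\equiv0$, testing with $v_j(0)$ gives $\|v_j(0)\|_{H^1}\le C\delta_j$, so $E(v_j(0))\le C\delta_j^2$. If $w>0$, the convergence is smooth and the nonlinearity is analytic near the range of $w$. Simon's inequality \cite[Theorem 3]{Sim83} then gives $|E(v_j(0))-E(w)|\le C\|\M(v_j(0))\|_{L^2}^{1+\gamma'}$. Since $\Theta_j(0)\le E(v_j(0))$, we obtain \eqref{E:goal} in both cases.

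If $w$ is singular, apply Proposition \ref{prop:main}. By Lemma \ref{lem:scale}(iii), its last term is either $O(\delta_j^{4/3})$ or negative for large $j$. So \eqref{E:goal} holds with $\gamma'=\min\{\gamma,\frac13\}$.

\subsection{The case $a=1$}
Now $d\ge3$, $p=\frac{d+2}{d-2}$ and $\Lambda=\frac{d(d-2)}4$. Thus $\M(w)=0$ is the Yamabe equation on $\Sp^d$. Its positive solutions, the bubbles, all have the same energy $E_*$. We drop the index $j$.

\begin{lemma}\label{lem:H-1}
If $\delta$ is small, there is $t_0\in(-1,1)$ such that
\[
\|v(t_0)\|_{H^1}\le C,\qquad\|\M(v(t_0))\|_{H^{-1}}\le C\delta,\qquad|\Theta(0)-E(v(t_0))|\le C\delta^2 .
\]
\end{lemma}

\begin{proof}
Let $\varrho(t,\theta)$ be the largest $\rho\le\frac14$ such that $v\le\rho^{-m}$ on $B_\rho(t,\theta)$, or $0$ if there is none. This function is $1$-Lipschitz. On $B_\varrho$ the function $v_t$ solves a linear equation with potential $O(\varrho^{-2})$. Caccioppoli's inequality and a Whitney covering of $\{\varrho>0\}$ give $\int_{-1}^1\int\varrho^2v_{tt}^2\le C\delta^2$. So we can choose $t_0$ such that:
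\begin{itemize}
\item $\|v(t_0)\|_{H^1}\le C$ and $\int_{\{t=t_0\}}\varrho^2v_{tt}^2+v_t^2\le C\delta^2$;
\item \eqref{E:max} holds on intervals centered at $t_0$;
\item for every $\chi$, the quantity $\int\chi H(t_0)$ is given by the actual integral on the slice.
\end{itemize}
The last condition holds for almost every $t_0$, by density of a countable set of $\chi$. The first and third assertions of the lemma follow.

Let $\nu$ be the measure $(|\nabla v|^2+v^{p+1})(t_0,\theta)\,d\theta$. We claim that there are $\eps_1,c>0$ such that, for $\rho\le\frac14$,
\begin{equation}\label{E:slice-reg}
\nu(B_\rho(\theta))\le\eps_1\quad\Longrightarrow\quad\varrho(t_0,\theta)\ge c\rho .
\end{equation}
Take cut-offs $\chi$ on $B_\rho(\theta)$ and $\vartheta$ on $(t_0-\rho,t_0+\rho)$, at scale $\rho$, and put $\xi=\vartheta\chi$. Write $\omega=\eps_1^{2/(p+1)}+\delta$. By H\"older's inequality on the slice and \eqref{E:max}, $\rho^{-2}\int_{B_\rho(\theta)}v(t)^2\le C\omega$ for $|t-t_0|\le\rho$. Also $\int\chi H(t_0)\le C\omega$. By \eqref{E:H1}, \eqref{E:max} and Theorem \ref{thm:reg}(i), $\int\chi H(t)$ varies by at most $C\delta$ on this interval. Using these facts and \eqref{E:H3}, we obtain
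\[
\iint\xi\big(\tfrac12|\nabla v|^2-\tfrac1{p+1}v^{p+1}\big)\le C\omega\rho,\qquad\iint\xi\big(v^{p+1}-|\nabla v|^2\big)\le C\omega\rho .
\]
As $p>1$, it follows that $\rho^{-1}\iint\xi(|Dv|^2+v^2+v^{p+1})\le C\omega$. Theorem \ref{thm:reg}(ii) now gives \eqref{E:slice-reg}.

The measure $\nu$ has no atoms, so $v$ is smooth near the whole slice. Its mass is bounded. By \eqref{E:slice-reg} and Vitali's lemma, the set $\{\varrho(t_0,\cdot)<c\rho\}$ is therefore covered by boundedly many balls of radius $5\rho$. Thus $1/\varrho(t_0,\cdot)$ is bounded in $L^{d,\infty}(\Sp^d)$. H\"older's inequality in Lorentz spaces and the embedding $H^1\subset L^{\frac{2d}{d-2},2}$ give $\|\phi/\varrho\|_{L^2}\le C\|\phi\|_{H^1}$. By duality $\|v_{tt}(t_0)\|_{H^{-1}}\le C\delta$, and the second assertion follows from \eqref{E:cyl}.
\end{proof}

We transfer the following results from $\R^d$ by stereographic projection. Let $\phi_j\ge0$ be bounded in $H^1(\Sp^d)$, with $\Gamma_j=\|\M(\phi_j)\|_{H^{-1}}\to0$. By Struwe \cite{Str84}, along a subsequence $\phi_j$ is asymptotic in $H^1$ to a sum of $k\ge0$ weakly interacting bubbles, and $E(\phi_j)\to kE_*$. By \cite{CFM18,FG20,DSW21}, there are sums $S_j$ of $k$ bubbles such that $\|\phi_j-S_j\|_{H^1}$ is at most
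\[
C\Gamma_j\ \ (d\le5),\qquad C\Gamma_j|\log\Gamma_j|^{1/2}\ \ (d=6),\qquad C\Gamma_j^{\frac{d+2}{2(d-2)}}\ \ (d\ge7).
\]
For $k=0$ the bound $C\Gamma_j$ follows from Sobolev's inequality. In every case $\|\phi_j-S_j\|_{H^1}\le C\Gamma_j^{1/2+1/d}$.

Apply this to the slices $\phi_j$ of Lemma \ref{lem:H-1}. Then $\Theta_0=kE_*$. The Hessian of $E$ is bounded on bounded subsets of $H^1$, so Taylor expansion about $\phi_j$ gives
\[
E(\phi_j)\le E(S_j)+C\delta_j^{1+2/d}.
\]
It remains to note that the interaction of positive bubbles lowers the energy, as in Bahri--Coron \cite{BC88}. If $S=\sum_iW_i$, convexity gives $S^{p+1}=\sum_iW_iS^p\ge\sum_iW_i^{p+1}+p\sum_{i\ne l}W_i^pW_l$. Hence
\[
E(S)\le kE_*+\Big(\frac12-\frac p{p+1}\Big)\sum_{i\ne l}\int W_i^pW_l\le kE_* .
\]
This proves \eqref{E:goal} with $\gamma'=2/d$, and completes the proof of Theorem \ref{thm:loj}.\qed

\section{Proof of Theorems \ref{thm:main} \& \ref{thm:order}}\label{sec:proofs}

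\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypotheses on $p$ say that $0<a<2$. Use cylinder variables centered at $x_0$. By Theorem \ref{thm:reg}(i), the energy of $v$ on $(t-3,t+3)\times\Sp^d$ is bounded for large $t$. So $\Theta(t)$ decreases to a finite limit $\Theta_0$, and
\[
J(t):=\Theta(t)-\Theta_0=a\int_t^\infty\|v_t\|_{L^2}^2 .
\]
For large $t$, Theorem \ref{thm:loj} gives $J(t)\le C(J(t-3)-J(t+3))^{(1+\gamma)/2}$. With $J_k=J(6k)$ and $\kappa=\frac2{1+\gamma}\in(1,2)$, this implies
\[
J_{k+1}^\kappa\le C(J_k-J_{k+1}).
\]
We iterate as in \cite[Section 3.15]{Sim96}. We may assume all $J_k>0$. Treating separately the cases $J_{k+1}\ge\frac12J_k$ and $J_{k+1}<\frac12J_k$, we find $J_{k+1}^{1-\kappa}-J_k^{1-\kappa}\ge c>0$ for large $k$. Hence $J(t)\le Ct^{-1-2\gamma_1}$, where $\gamma_1=\frac\gamma{1-\gamma}$. Cauchy--Schwarz on dyadic blocks now gives
\begin{equation}\label{E:dini}
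\sum_{k\ge K}\Big(\int_k^{k+1}\|v_t\|_{L^2}^2\Big)^{1/2}\le CK^{-\gamma_1}.
\end{equation}
So $v(t)$ converges in $L^2(\Sp^d)$ to some $w$, at the rate $t^{-\gamma_1}$. This is the asserted uniqueness and rate. If $a\ne1$, strong convergence follows from Theorem \ref{thm:reg}(iii), and it implies convergence of the measures.

Let $a=1$. By \eqref{E:H1}, \eqref{E:dini} and the energy bound, $\int\chi H(t)$ has a limit as $t\to\infty$ for every $\chi$. Along the translates of $v$ we have $v\to w$ and $v_t\to0$ in $L^2_{\rm loc}$. So $\frac12|\nabla v|^2-\frac1{p+1}v^{p+1}$ converges in distributions, and so does $|\nabla v|^2-v^{p+1}$, by \eqref{E:H3}. Hence $|\nabla v|^2$ and $v^{p+1}$ converge separately. This gives convergence of the measures on $\R^n\setminus\{0\}$. No mass accumulates at the origin, by Theorem \ref{thm:reg}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
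(i) Suppose $E(w_j)$ is strictly decreasing. By \eqref{E:profile} it has a limit $\Theta_0\ge0$, and the $w_j$ are bounded in $H^1\cap L^{p+1}$. Theorem \ref{thm:loj} with $\delta=0$ gives $E(w_j)\le\Theta_0$ for large $j$, a contradiction.

(ii) Suppose $E(w_j)\ge E(w)$ along a subsequence. The convergence is strong, by Theorem \ref{thm:reg}. Apply Section \ref{sec:estimates} to $v_j=w_j$, for which any sequence $0<\delta_j\to0$ is admissible. Let $\lambda_j^*$ be the least $\rho>0$ satisfying \eqref{E:lambda}. It is positive because $w_j$ is smooth, and it tends to zero. Take $\delta_j=(\lambda_j^*)^{2b}$. Then $\lambda_j=\lambda_j^*$ and $\delta_j<\lambda_j^{3b/2}$, so some $\mu_i$ is positive. Moreover $\delta_j^{1+\gamma}=o(\lambda_j^{2b})$. Proposition \ref{prop:main} gives $E(w_j)<E(w)$ along a further subsequence, a contradiction.
\end{proof}

\end{document}
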